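\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\bar\rho}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title{A sharp Faber--Krahn inequality for Maxwell's equations in convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^3$ be a bounded convex domain with surface area $|\partial\Omega|$, and let $\lambda(\Omega)$ be the first eigenvalue of Maxwell's equations in $\Omega$ with perfectly conducting walls. We prove that $\lambda(\Omega)|\partial\Omega|>2\pi j^2$, where $j$ is the first positive zero of the Bessel function $J_0$. The constant is optimal and is approached by circular cylinders collapsing to a disk. This solves the problem of minimizing $\lambda$ among convex cavities of given surface area, and shows that the problem has no minimizer. The proof cuts $\Omega$ into thin layers whose thickness is determined by their curvature, and estimates the contribution of each layer by means of one-dimensional weights.
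\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded convex domain with outer unit normal $\n$. The resonances of a cavity of shape $\Omega$ with perfectly conducting walls are governed by the problem
\begin{equation}\label{MP}
\left\{
\begin{array}{ll}
\curl\curl E=\lambda E,\quad \dv E=0 &\mbox{in}\>\Omega,\\[2mm]
E\times\n=0 &\mbox{on}\>\partial\Omega.
\end{array}
\right.
\end{equation}
Its spectrum is discrete and positive, and the lowest eigenvalue is
$$
\lambda(\Omega)=\min\left\{\frac{\int_\Omega|\curl E|^2}{\int_\Omega|E|^2}:\> E\in H_0(\curl;\Omega)\setminus\{0\},\> \dv E=0\right\}.
$$
Here $H_0(\curl;\Omega)$ consists of the $L^2$ fields whose extension by zero has its curl in $L^2(\R^3)$. Thus $\lambda(\Omega)$ is the best constant in the Poincar\'e inequality for the curl.

Lower bounds for $\lambda(\Omega)$ are delicate, because the unknown is a constrained vector field to which neither the maximum principle nor rearrangement applies. The usual Faber--Krahn inequality is in fact false. Krej\v ci\v r\'\i k, Lamberti and Zaccaron \cite{KLZ} showed that $\lambda$ can be arbitrarily small for fixed volume and, if convexity is dropped, also for fixed surface area.

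For convex domains two kinds of estimates are available. First, $\lambda(\Omega)$ is at least the first nontrivial Neumann eigenvalue \cite{GS,P}, so the Payne--Weinberger inequality \cite{PW} gives
\begin{equation}\label{pw}
\lambda(\Omega)\ge\frac{\pi^2}{\operatorname{diam}(\Omega)^2}.
\end{equation}
Second, Savo \cite{S} proved that $\lambda(\Omega)$ is comparable to the inverse square of the second longest axis of the John ellipsoid. His theorem implies that the scale invariant product $\lambda(\Omega)|\partial\Omega|$ has a positive infimum over convex domains. One is thus led to the Faber--Krahn problem for convex cavities: to find this infimum and to decide whether it is attained. The ball is not a minimizer, since flat boxes do better. To our knowledge the problem has remained open. For recent work on optimizing $\lambda$ among convex sets we refer to Henrot, Mazari-Fouquer, Privat and Stantejsky \cite{HMPS}, and for related results to \cite{FM,KLZ,LZ}.

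Let $j=2.4048\ldots$ be the first positive zero of $J_0$. We prove the following.

\begin{theorem}\label{main}
Every bounded convex domain $\Omega\subset\R^3$ satisfies
\begin{equation}\label{FK}
\lambda(\Omega)>\frac{2\pi j^2}{|\partial\Omega|}.
\end{equation}
The constant is sharp: $\lambda(\Omega)|\partial\Omega|\to2\pi j^2$ for right circular cylinders of fixed radius whose height tends to zero.
\end{theorem}

No symmetry, smoothness or thinness is assumed. Applied to thin cylinders, \eqref{FK} reduces to the classical Faber--Krahn inequality for convex membranes. Since $|\partial\Omega|\le\pi\operatorname{diam}(\Omega)^2$, it also raises the constant in \eqref{pw} from $\pi^2=9.86\ldots$ to $2j^2=11.56\ldots$; we do not claim that this last constant is optimal.

Our use of layers resembles an idea of Brandolini, Chiacchio, Dryden and Langford \cite{BCDL}. To estimate a Neumann eigenvalue, they replace the straight slices of \cite{PW} by thin curved layers that follow the boundary, treat each layer by a one-dimensional weighted inequality, and add the results. In their setting a symmetry ensures that the orthogonality constraint holds on every layer. The constraints in \eqref{MP} do not pass to layers, so we remove the layers one at a time and estimate the resulting change in $1/\lambda$. We also give each layer a thickness proportional to the harmonic mean of its principal curvatures, so that every layer accounts for the same amount of surface area. The weights come from the radial problem in the disk.

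Curvature flows have been used to prove isoperimetric inequalities by Topping \cite{T} and Schulze \cite{Sch}, among others. The flow that we need was studied by Andrews \cite{A}, and the first variation of Maxwell eigenvalues is known \cite{Ji,LZ}. The new ingredient is the sharp estimate for a single layer, Proposition \ref{layer}.

In \S 2 we deduce the non-strict form of \eqref{FK} from this estimate, which is proved in \S 3. In \S 4 we rule out equality and discuss some examples. The appendix collects the divergence computations.

\section{Proof of the main inequality}

We call $\Omega$ \emph{regular} if $\partial\Omega$ is smooth with principal curvatures $0<\kappa_1\le\kappa_2$, and we then write $H=\kappa_1+\kappa_2$ and $K=\kappa_1\kappa_2$. The layers are supplied by the following case of the main theorem of \cite{A}.

\begin{lemma}\label{flow}
If $\Omega$ is regular, there is a smooth family of regular domains $\Omega_t$, $0\le t<T$, with $\Omega_0=\Omega$, whose boundaries move inward with normal speed $K/H$ and which shrink to a point as $t\to T<\infty$.
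\end{lemma}

By the first variation of area and the Gauss--Bonnet theorem,
\begin{equation}\label{area}
\frac{d}{dt}|\partial\Omega_t|=-\int_{\partial\Omega_t}K=-4\pi,\qquad\text{so that}\qquad T=\frac{|\partial\Omega|}{4\pi}.
\end{equation}

If $E$ is an eigenfield for $\lambda=\lambda(\Omega)$, we put $B=\lambda^{-1/2}\curl E$. Then $\curl B=\lambda^{1/2}E$, $\dv B=0$, $B\cdot\n=0$ on $\partial\Omega$, and $\int_\Omega|B|^2=\int_\Omega|E|^2$. We say that $E$ is \emph{normalized} if these integrals equal $1$. Both fields are real analytic in $\Omega$. When $\Omega$ is regular they are smooth up to the boundary, and $\int_\Omega|\nabla E|^2\le\lambda\int_\Omega|E|^2$ (see \cite{ABDG}).

\begin{lemma}\label{transplant}
Let $\Phi:\Omega\to\Omega'$ be an orientation preserving bi-Lipschitz map between bounded convex domains, and let $E$ be a normalized first eigenfield of $\Omega$. Then
\begin{equation}\label{tr}
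\lambda(\Omega')\le\lambda(\Omega)\int_\Omega\frac{|D\Phi\,B|^2}{\det D\Phi}\int_\Omega\frac{|D\Phi\,E|^2}{\det D\Phi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\widetilde E=(D\Phi\,E/\det D\Phi)\circ\Phi^{-1}$, define $\widetilde B$ in the same way, and let $E'=(D\Phi^{-T}E)\circ\Phi^{-1}$. The change of variables formulas give
$$
E'\in H_0(\curl;\Omega'),\qquad \curl E'=\lambda(\Omega)^{1/2}\widetilde B,\qquad \dv\widetilde E=0,\qquad \int_{\Omega'}E'\cdot\widetilde E=1.
$$
Choose $\phi\in H_0^1(\Omega')$ so that $E''=E'-\nabla\phi$ is divergence free. Then $\int_{\Omega'}E''\cdot\widetilde E=1$, hence $\|E''\|_2\ge1/\|\widetilde E\|_2$. Using $E''$ as a test field gives \eqref{tr}.
\end{proof}

The estimate for a single layer reads as follows. The remainder term will be needed only in \S 4.

\begin{proposition}\label{layer}
There is an absolute constant $c_0>0$ such that, if $\Omega$ is regular and $E$ is a normalized first eigenfield, then
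\begin{equation}\label{key}
j^2\int_{\partial\Omega}\big(|B|^2-|E|^2\big)\frac KH\le2\lambda(\Omega)-c_0\,\mathcal R(E),
\qquad
\mathcal R(E)=\int_{\{5|E|>3|B|\}}|E|^2\Big|\nabla\frac{E}{|E|}\Big|^2.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, apart from strictness]
Suppose first that $\Omega$ is regular, and let $\lambda(t)=\lambda(\Omega_t)$. Lemma \ref{transplant}, used in both directions, shows that $\lambda(t)$ is continuous. Fix $t$ and a normalized first eigenfield $E$ of $\Omega_t$. For $t'>t$ close to $t$, choose diffeomorphisms $\Omega_t\to\Omega_{t'}$ depending smoothly on $t'$, starting from the identity, with initial velocity $Z$ equal to $-(K/H)\n$ on $\partial\Omega_t$. Differentiating the right-hand side of \eqref{tr}, we bound the upper right Dini derivative of $\lambda$:
$$
D^+\lambda(t)\le\lambda(t)\int_{\Omega_t}\mathcal T:\nabla Z,\qquad
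\mathcal T=2E\otimes E+2B\otimes B-(|E|^2+|B|^2)I.
$$
We have $\dv\mathcal T=2\curl E\times E+2\curl B\times B=0$ in $\Omega_t$, and $\mathcal T\n=(|E|^2-|B|^2)\n$ on $\partial\Omega_t$. Hence
$$
D^+\lambda(t)\le\lambda(t)\int_{\partial\Omega_t}\big(|B|^2-|E|^2\big)\frac KH.
$$
By Proposition \ref{layer}, the lower right Dini derivative of the continuous function $\Psi(t)=1/\lambda(t)+2t/j^2$ satisfies
\begin{equation}\label{dini}
D_+\Psi(t)\ge\frac{c_0\,\mathcal R(E)}{j^2\lambda(t)^2}\ge0.
\end{equation}
So $\Psi$ is non-decreasing. Since $\lambda(t)\to\infty$ as $t\to T$ by \eqref{pw}, we obtain from \eqref{area} that
\begin{equation}\label{weak}
\frac1{\lambda(\Omega)}\le\frac{2T}{j^2}=\frac{|\partial\Omega|}{2\pi j^2}.
\end{equation}

Now let $\Omega$ be any bounded convex domain containing the origin, and take regular domains $\Omega^i$ converging to $\Omega$ in the Hausdorff distance. Then $|\partial\Omega^i|\to|\partial\Omega|$. The gauge functions $G_i$ of $\Omega^i$ converge to the gauge function $G$ of $\Omega$, and by convexity their gradients converge boundedly almost everywhere. The maps $\Phi_i(x)=xG(x)/G_i(x)$ from $\Omega$ onto $\Omega^i$ are therefore uniformly bi-Lipschitz, with $D\Phi_i\to I$ almost everywhere. Lemma \ref{transplant} and dominated convergence give
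\begin{equation}\label{usc}
\limsup_{i\to\infty}\lambda(\Omega^i)\le\lambda(\Omega),
\end{equation}
and \eqref{weak} follows for $\Omega$.

For sharpness, let $\Omega$ be the cylinder $\{x_1^2+x_2^2<1,\ 0<x_3<h\}$. The field $\big(0,0,J_0(j\sqrt{x_1^2+x_2^2})\big)$ is admissible and has Rayleigh quotient $j^2$. Thus $\lambda(\Omega)|\partial\Omega|\le2\pi j^2(1+h)$.
\end{proof}

\section{The estimate for a single layer}

In this section we prove Proposition \ref{layer}. By scaling we may assume that $\lambda(\Omega)=1$, so that $\curl E=B$ and $\curl B=E$. The classical Gaffney identities follow from the divergence theorem applied to $\nabla_BB$ and $\nabla_EE$. We shall apply it to a weighted combination of these fields, with weights depending on the ratio $|E|/|B|$. Three further terms, which have no boundary flux, are added to control the divergence. All decimals below are exact rational numbers.

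\subsection{The weights}
In the flat disk one has $|E|=J_0(r)$ and $|B|=J_1(r)$. Accordingly, for $0<r\le j$ we set
$$
d=\frac{J_0(r)}{J_1(r)},\qquad \rho=rd,\qquad \br=1-\rho,\qquad \nu=2-\rho,
$$
$$
\eps=r^{-2},\qquad \xi=\eps\rho,\qquad \eta=\eps\nu,\qquad \theta=\xi\nu=\rho\eta,\qquad W=1+d^2-\frac dr=1-\xi\br.
$$

\begin{lemma}\label{bessel}
As $r$ runs through $(0,j]$, the function $d$ decreases from $\infty$ to $0$ and $\rho$ decreases from $2$ to $0$. Moreover,
\begin{align}
\tfrac14+\tfrac1{24}\nu\le\eta&\le\tfrac14+0.046\,\nu&&\text{if }\rho\ge1,\label{eta}\\
\tfrac1{4\nu}+0.044\le\eps&\le\tfrac1{4\nu}+0.049&&\text{if }\rho\le1,\label{eps}\\
\sqrt{r^2+d^2}+d&\ge j&&\text{for all }r.\label{rd}
\end{align}
\end{lemma}

\begin{proof}
The functions $b_i=rJ_{i-1}/J_i$ satisfy $b_i=2i-r^2/b_{i+1}$ and are positive for $i\ge2$. Since $\rho=b_1$, we get $\eta=1/b_2$ and then $\eta=\frac14+\nu/(4b_3)$. The power series give $b_5\ge10(1-r^2/20)>7$. Hence $7.1\le b_4\le8$, and
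$$
6-r^2/7.1\le b_3\le6-r^2/8.
$$
As $j^2<5.79$, we always have $\frac1{24}\le1/(4b_3)\le0.049$. If $\nu\le1$, then $r^2\le4$, and \eqref{eta} follows. If $\nu\ge1$, then $\eps\le0.299$, so $b_3\le5.59$, and \eqref{eps} follows.

Bessel's equation gives $d'=-W$ and $\rho'=-r(1-\theta)$. Since $\eta<\frac12$, we have $\theta<1$ and $r^2W=r^2+\rho^2-\rho\ge2\nu+\rho^2-\rho\ge\frac74$. This proves the monotonicity statements. Finally $r(W/r)'=d(r^{-2}-2W)\le0$, so $W\ge r/j$. Integrating from $r$ to $j$ gives $2jd\ge j^2-r^2$, which implies \eqref{rd}.
\end{proof}

We define three continuous weights by
$$
(\omega,\varphi,\zeta)=
\begin{cases}
(r^2-\rho^2,\ 1,\ 1)&\text{if }\rho\le1,\\
(r^2-\rho\nu,\ \nu+h,\ \nu/\rho)&\text{if }\rho\ge1,
\end{cases}
$$
where $h$ is determined by the linear equation $\varphi'=2h/d$ and the condition $h=0$ at $\rho=1$. As a function of $\nu\in[0,1]$, it satisfies
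$$
\frac{dh}{d\nu}=\frac{2h}{\rho(1-\theta)}-1,\qquad h(1)=0.
$$
For $\rho\ge1$, \eqref{eta} gives
\begin{equation}\label{theta}
\max\{0.29,\tfrac14\rho\}\le\theta\le\tfrac12-0.158\,\nu-0.046\,\nu^2,\qquad 1-0.3\,\nu\le\rho(1-\theta)\le1.
\end{equation}
Therefore
$$
\int_\nu^1\Big(\frac{1-0.3\,x}{1-0.3\,\nu}\Big)^{20/3}dx\le h\le\int_\nu^1e^{-2(x-\nu)}dx.
$$
The left-hand side equals $\frac1{2.3}\big[1-0.3\nu-0.7^{23/3}(1-0.3\nu)^{-20/3}\big]$. It is concave in $\nu$ and exceeds $0.4$ at $\nu=0$. Thus
\begin{equation}\label{h}
0.4(1-\nu)\le h\le\min\{1-\nu,\,0.44\}.
\end{equation}

We now regard $r$, and with it all the quantities above, as functions on $\overline\Omega$ through the relation
$$
d(r)=|E|/|B|.
$$
Let $c$ and $\sigma\ge0$ be the cosine and sine of the angle between $E$ and $B$, and let $\tau=c^2$. Put
$$
N=B\times E,\qquad X=(N\cdot\nabla_BB)N-(N\cdot\nabla_NB)B,
$$
and, with $\br_+=\max\{\br,0\}$,
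\begin{equation}\label{Y}
Y=\omega\,\nabla_BB+\varphi\,\nabla_EE+\zeta\,\frac{E\cdot B}{|B|^2}\,\nabla_BE-\frac{2\rho\br_+}{|E|^2|B|^2}\,X+\frac{\br_+}2\,\tau N.
\end{equation}

The field $Y$ extends to a Lipschitz field on $\overline\Omega$. Indeed, it is affine in $(\nabla E,\nabla B)$, with coefficients that are homogeneous of degree one or two in $(E,B)\in\R^6$, continuous across $\{\rho=1\}$, and piecewise smooth where $E,B\ne0$. Near points with $B=0\ne E$, the weights are smooth functions of $r^2$, hence of $|B|^2/|E|^2$, and $\zeta=O(r^2)$; so the coefficients are smooth there. Near points with $E=0\ne B$, $r$ is a smooth function of $|E|/|B|$. The only non-smooth factors are then $|E|$, $E\otimes E/|E|$ and $E\otimes E\otimes E/|E|^2$, all of which are Lipschitz.

\begin{lemma}\label{bdry}
On $\partial\Omega$ we have $-Y\cdot\n\ge j^2(|B|^2-|E|^2)K/H$.
\end{lemma}

\begin{proof}
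On the boundary $E$ is normal, while $B$ and $N$ are tangential. So the last three terms of \eqref{Y} have no normal component. If $\mathrm{II}$ is the second fundamental form, then $\n\cdot\nabla_BB=-\mathrm{II}(B,B)$, and $\dv E=0$ gives $\n\cdot\nabla_EE=-H|E|^2$. Since $\omega,\varphi\ge0$,
$$
-Y\cdot\n\ge\omega\kappa_1|B|^2+\varphi H|E|^2\ge0.
$$
We may therefore assume that $|B|=1$ and $d<1$. By definition $\omega\ge r^2(1-d^2)$. Also $\varphi\ge1-d^2$, because for $\rho\ge1$ we have $r\le2$ and $1-\varphi\le\rho-1\le\rho^2/4\le d^2$. By the Cauchy--Schwarz inequality,
$$
-Y\cdot\n\ge(1-d^2)\big((r^2+d^2)\kappa_1+d^2\kappa_2\big)\ge(1-d^2)\big(\sqrt{r^2+d^2}+d\big)^2\frac KH,
$$
and \eqref{rd} completes the proof.
\end{proof}

\begin{lemma}\label{int}
At every point where $E\ne0$, $B\ne0$ and $\rho\ne1$, we have $\dv Y+2|B|^2\ge0$. If moreover $\rho>1$, then $\dv Y+2|B|^2\ge c_0|E|^2\,|\nabla(E/|E|)|^2$ with an absolute constant $c_0>0$.
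\end{lemma}

\begin{proof}[Proof of Proposition \ref{layer}]
If $\rho\le1$, then $d^2=\eps\rho^2<0.3$. Hence $\rho>1$ wherever $5|E|>3|B|$, and this set is non-empty because $E$ and $B$ have the same norm. By analyticity the sets $\{E=0\}$, $\{B=0\}$ and $\{\rho=1\}$ are null. The divergence theorem and Lemmas \ref{bdry} and \ref{int} now give \eqref{key}.
\end{proof}

It remains to prove Lemma \ref{int}. Fix a point; by homogeneity we may assume that $|B|=1$ there. Choose a positive orthonormal basis with $B=e_2$ and $E=d(ce_2+\sigma e_3)$ at that point, and write $F_{il}=e_i\cdot\nabla_{e_l}F$ for a field $F$. Maxwell's equations say that
\begin{equation}\label{matrices}
(E_{il})=\begin{pmatrix}p_1&n&k\\ n&p&y\\ k-1&y&p_3\end{pmatrix},\qquad
(B_{il})=\frac1r\begin{pmatrix}q_1&-s&t_+\\ \rho\sigma-s&q&x\\ t_-&x&q_3\end{pmatrix},
\end{equation}
$$
p_1=-\tfrac p2-z,\quad p_3=-\tfrac p2+z,\quad q_1=-\tfrac q2-v,\quad q_3=-\tfrac q2+v,\quad t_\pm=t\pm\tfrac12\rho c,
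$$
for ten real numbers $p,y,z,q,x,v,k,n,s,t$. We also set
$$
P^2=\tfrac32p^2+2y^2+2z^2,\qquad U=(cp+\sigma y,\ cy+\sigma p_3),\qquad R=(p,y),\qquad V=(q,x).
$$
The vectors $U$ and $R$ are images of unit vectors under a symmetric trace-free $3\times3$ matrix of Hilbert--Schmidt norm $P$. Hence
\begin{equation}\label{UR}
|U|^2,\ |R|^2\le\tfrac23P^2.
\end{equation}
Formulas \eqref{A1}--\eqref{A5} of the appendix show that
$$
\dv Y+2=\F(p,y,z,q,x,v)+\G(k,n,s,t),
$$
where $\F$ is a quadratic form and $\G$ is a quadratic polynomial. We prove that each is non-negative.

For a function $F$ of $r$ we write $F^*=(d/W)F'$. From $\rho'=-r(1-\theta)$ and $W-\xi=1-\theta$ we find
\begin{equation}\label{star}
\rho^*=-\rho\,\frac{1-\theta}W,\quad (r^2-\rho\nu)^*=2\rho\nu,\quad (r^2-\rho^2)^*=2\rho(\rho+\mu),\quad\text{where }\mu=\frac{1-\xi\rho}W.
\end{equation}

\subsection{Proof of Lemma \ref{int} when $\rho>1$}
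Here $0<\nu<1$, $\frac12\nu\le\zeta\le\nu$ and $\varphi^*=2h/W$. Put $\ell=\xi\varphi^*-2\nu$, $\ell_+=\max\{\ell,0\}$ and $m=\zeta^*/\zeta$. By \eqref{star}, $2/m=\nu+\theta/(1-\theta)$, which by \eqref{theta} lies between $1+\nu^2/3$ and $2$. In particular $1\le m\le2-\nu^2/2$. Together with \eqref{eta}, \eqref{theta}, \eqref{h} and $\xi\le W$, this gives
\begin{equation}\label{IIb}
\eta(m+1)\le0.8,\qquad \tfrac14m^2\zeta\le0.6\,\nu,\qquad \frac{\eta^2}{1-\theta}\le\frac2{15},\qquad -2\nu\le\ell\le0.88-2\nu.
\end{equation}
We claim that
\begin{equation}\label{margin}
\tfrac32\varphi-\varphi^*-\tfrac14m^2\zeta-\tfrac1{6.56}\ell^2-\tfrac14\ell_+\ge0.19.
\end{equation}
Since $r^2\le4\nu$, we have $1/W\le4\nu/(2+\nu+\nu^2)\le1-(1-\nu)^2$. Thus
$$
\tfrac32\varphi-\varphi^*\ge\tfrac32\nu+h\big(2(1-\nu)^2-\tfrac12\big).
$$
By \eqref{h}, this is at least $0.6-0.7\nu+2\nu^2$ if $\nu\le\frac12$, and at least $1.5\nu-0.1$ if $\nu\ge\frac12$. By \eqref{IIb}, the last three terms subtracted in \eqref{margin} add up to at most $0.6\nu+\max\{0.61\nu^2,\,0.34-0.76\nu\}$. Comparing these quadratic polynomials proves \eqref{margin}.

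\medskip
\noindent\emph{The form $\F$.} Adding \eqref{A1}--\eqref{A3}, we obtain
\begin{align*}
\F={}&\varphi P^2-\varphi^*|U|^2+\zeta|R|^2-m\zeta c\,U\cdot R+\tfrac{3+\theta}2q^2+2x^2+2(1-\theta)v^2\\
&+V\cdot(\ell U+\eta MR)+\eta v(\sigma y+2cz),
\end{align*}
where
$$
M=\big(m+\tfrac34\big)cI+\tfrac34\sigma\begin{pmatrix}0&-1\\1&0\end{pmatrix}+\tfrac14\begin{pmatrix}-c&\sigma\\ \sigma&c\end{pmatrix}.
$$
The terms containing $v$ are at least $-P^2/30$, by \eqref{IIb}. Since $(3+\theta)/2\ge1.64$, the terms containing $V$ are at least $-|\ell U+\eta MR|^2/6.56$. The first two summands of $M$ form a multiple of a rotation, and the third is a multiple of a reflection. It follows that $\|M\|\le m+1$ and
$$
\Big\|m\zeta cI+\frac{\ell\eta}{3.28}M\Big\|\le m\zeta+\tfrac14\ell_+ ;
$$
when $\ell<0$ we use here that $|\ell|\eta(m+1)/3.28\le\nu/2\le m\zeta$. Finally, $\zeta|R|^2-m\zeta|U||R|\ge-\frac14m^2\zeta|U|^2$ and $\eta^2\|M\|^2/6.56\le0.1$. By \eqref{UR} and \eqref{margin},
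\begin{equation}\label{FII}
\F\ge\tfrac23(0.19-0.1-0.05)P^2\ge0.02\,P^2.
\end{equation}

\medskip
\noindent\emph{The polynomial $\G$.} Put
$$
s_0=s-\sigma,\qquad k_0=k-\tfrac12\tau,\qquad n_0=n+\tfrac12c\sigma,\qquad k_1=\sigma k_0+cn_0,\qquad \Pi=(k_0^2+n_0^2)^{1/2}.
$$
Then $|k_1|\le\Pi$ and $|n|\le\Pi+\frac12|c|$. From \eqref{A1}--\eqref{A3},
\begin{align*}
\G={}&S\tau+2\varphi\Pi^2-\varphi^*k_1^2+\zeta n^2-m\zeta c\,nk_1+\Lambda c\sigma n\\
&+2s_0^2-s_0\big(\ell k_1+\eta(m+1)cn\big)+2(1-\theta)t^2+\eta t\big(\sigma n_0+2ck_0-\tfrac32c\sigma^2\big),
\end{align*}
where
$$
S=2-\tfrac12\big(\varphi+(1-\theta)\rho^2+\theta\big)\ge1-\tfrac12(h+\theta),\qquad \Lambda=\tfrac2\rho-\eta\big(4-\tfrac\nu2\big)\in[0,\zeta],
$$
by \eqref{theta} and \eqref{eta}. The terms containing $t$ are at least
$$
-\tfrac1{60}\big(2\Pi+\tfrac32|c|\big)^2\ge-0.1\,\Pi^2-0.1125\,\tau.
$$
After minimizing in $s_0$, we are left with $-\frac18\ell^2k_1^2$ and with terms containing $n$. The latter are at least
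\begin{multline*}
\zeta n^2-\zeta\big(m|k_1|+|c|\big)|n|-0.2\,\ell_+|k_1||n|-0.08\,n^2\\
\ge-\tfrac14\zeta\big(\tfrac53m^2\Pi^2+\tfrac52\tau\big)-\ell_+\big(\tfrac14\Pi^2+0.05\,\tau\big)-0.12\,\Pi^2-0.06\,\tau.
\end{multline*}
Using \eqref{margin}, and then \eqref{theta}, \eqref{h} and $\ell_+\le0.88(1-\nu)$, we conclude that
\begin{equation}\label{GII}
\begin{aligned}
\G&\ge\big(\tfrac12\varphi+0.19-0.4\nu-0.22\big)\Pi^2+\big(S-0.625\nu-0.05\ell_+-0.1725\big)\tau\\
&\ge0.07\,\Pi^2+0.03\,\tau.
\end{aligned}
\end{equation}

The components of $\nabla_{e_l}E$ orthogonal to $E$ are $E_{1l}$ and $\sigma E_{2l}-cE_{3l}$. By \eqref{matrices}, their squares are bounded by a constant times $P^2+\Pi^2+\tau$. So \eqref{FII} and \eqref{GII} prove the lemma in this case.\qed

\subsection{Proof of Lemma \ref{int} when $\rho<1$}
We first record some bounds on the coefficients. Put
$$
a=1-\xi\rho-\xi\br\sigma^2,\qquad f=\rho+\tfrac12(\mu-1+\xi),\qquad g=\rho+\mu-\tfrac12\xi.
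$$
We have $0.172\le\eps\le0.299$, and $\mu=1+\xi\mu_0$ with $\mu_0=(1-2\rho)/W\in[-1,1]$. Hence $\rho\le f\le\rho+\xi$. Also $\mu\ge1-\xi\rho\ge0.7$. If $\rho\le\frac12$, then \eqref{eps} gives
\begin{equation}\label{rangeA}
0.172\rho\le\xi\le0.216\rho,\qquad 1\le\mu\le1.03,\qquad g\le1.03+0.914\rho.
\end{equation}
If $\rho\ge\frac12$, we compare the convex function $\rho/(4\nu)$ with its chord and with its tangent at $\rho=1$. Then \eqref{eps} gives, in turn,
\begin{equation}\label{rangeB}
\begin{gathered}
\max\{0.21\rho,\ 0.294-0.544\br\}\le\xi\le0.3-0.38\br,\\
\mu\le1-\xi(1-2\br)\le0.706+1.132\br-1.088\br^2,\qquad 1.39\le g\le1.6.
\end{gathered}
\end{equation}

\medskip
\noindent\emph{The form $\F$.} Adding \eqref{A1}--\eqref{A4}, we obtain
\begin{align*}
\F={}&2z^2-2z\big[(1+\mu)\sigma x-\xi cv\big]+3y^2-2y\big[\sigma(\alpha_1q+\alpha_2v)+gcx\big]\\
&+\tfrac52p^2-2p\big[c(\beta_1q+\beta_2v)-f\sigma x\big]+2(1+\xi\mu)x^2+3\xi\br c\sigma x(q+2v)\\
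&+\big[\tfrac32+\xi\big(\tfrac12\rho+\tfrac12\br\sigma^2+\mu(1+\tau)\big)\big]q^2+2av^2-2\xi\mu\sigma^2qv,
\end{align*}
where
$$
\alpha_1=1+\tfrac12\mu(1+\tau)+\tfrac14\xi,\quad \alpha_2=2\br-\mu\sigma^2-\tfrac12\xi,\quad \beta_1=g+\tfrac14\xi-\tfrac12\mu\sigma^2,\quad \beta_2=-\mu\sigma^2.
$$
We minimize in $z,y,p$ and use $2|qv|\le q^2+v^2$ in the last term. This gives
\begin{equation}\label{Fred}
\begin{aligned}
\F\ge{}&(\sigma^2D_0+\tau D_1)x^2-2c\sigma x(\gamma_1q+\gamma_2v)+A_1q^2+A_2v^2\\
&-\tfrac13\sigma^2(\alpha_1q+\alpha_2v)^2-\tfrac25\tau(\beta_1q+\beta_2v)^2,
\end{aligned}
\end{equation}
with
\begin{align*}
A_1&=\tfrac32+\tfrac12\xi,& A_2&=2-\xi(2+\mu),\\
D_0&=2(1+\xi\mu)-\tfrac12(1+\mu)^2-\tfrac25f^2,& D_1&=2(1+\xi\mu)-\tfrac13g^2,\\
\gamma_1&=\tfrac13g\alpha_1-\tfrac25f\beta_1-\tfrac32\xi\br,& \gamma_2&=\tfrac13g\alpha_2-\tfrac25f\beta_2-\tfrac12\xi(1+\mu)-3\xi\br.
\end{align*}
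Since $1-\mu_0=2\rho-\mu_0\xi\br$, we have
$$
D_0=4\xi\rho+2\xi^2\rho\mu_0-\tfrac12\xi^2\mu_0^2-\tfrac25f^2\ge\rho^2\big(4\eps-\tfrac52\eps^2-\tfrac25(1+\eps)^2\big)\ge0.
$$
Moreover $D_1\ge\frac43$. For $\rho\le\frac12$ this follows from \eqref{rangeA}. For $\rho\ge\frac12$ it follows from $g\le1.6$ and $\xi\mu\ge\xi(1-\xi)\ge0.0939$. The terms containing $x$ in \eqref{Fred} are thus at least $-\frac34\sigma^2(\gamma_1q+\gamma_2v)^2$. By the Cauchy--Schwarz inequality, $\F\ge0$ will follow from
\begin{equation}\label{Sigma}
\Sigma_1+\Sigma_2\le1,\qquad\text{where }\ \Sigma_i=\frac1{A_i}\Big(\tfrac13\sigma^2\alpha_i^2+\tfrac25\tau\beta_i^2+\tfrac34\sigma^2\gamma_i^2\Big).
\end{equation}

Let $\Delta=\frac13g-\frac25f=\frac15-\frac1{15}\rho+\frac2{15}\mu-\frac{11}{30}\xi$. Since $\beta_1=\alpha_1-\br-\frac12\xi$,
$$
\gamma_1=\Delta\alpha_1+\tfrac25f\big(\br+\tfrac12\xi\big)-\tfrac32\xi\br.
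$$
Here $\Delta\ge0.116$, $\alpha_1\ge1.35$, $\xi\br\le0.075$ and $f(\br+\frac12\xi)\le\rho\br+\xi$. Hence
\begin{equation}\label{gamma1}
0\le\gamma_1\le\big(\tfrac15-\tfrac1{15}\rho+\tfrac2{15}\mu\big)\alpha_1+\rho\br\big(\tfrac25-\tfrac32\eps\big)-0.095\,\xi.
\end{equation}

Suppose that $\rho\le\frac12$. From \eqref{rangeA} and \eqref{gamma1},
$$
1.5\le\alpha_1\le0.515(3+\tau),\qquad 0\le\beta_1\le1.015+0.515\tau,\qquad \gamma_1\le0.34\,\alpha_1.
$$
With $A_1\ge\frac32$, these give $\Sigma_1\le0.669+0.052\tau-0.09\tau^2\le0.68$. Next, $-0.084\le\alpha_2\le(1+\tau)\br$ and $g\br\le1.03-\rho^2$, so that
$$
-0.32\le\gamma_2\le\tfrac13(1+\tau)(1.03-\rho^2)+0.502\rho-0.172\rho(4-3\rho)\le0.344(1+\tau).
$$
We also have $A_2\ge\max\{1.67,2\br^2\}$, $\sigma^2(1+\tau)^2\le\frac{32}{27}$ and $\tau\sigma^4\le\frac4{27}$. Therefore
$$
\Sigma_2\le\frac{32}{27}\Big(\frac16+\frac{3\cdot0.344^2}{4\cdot1.67}\Big)+\frac25\cdot\frac4{27}\cdot\frac{1.03^2}{1.67}\le0.3,
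$$
and \eqref{Sigma} holds.

Suppose that $\rho\ge\frac12$. From \eqref{rangeB} and \eqref{gamma1},
$$
\alpha_1\le0.51(3+\tau),\qquad 0\le\beta_1\le1.325+0.35\tau,\qquad \gamma_1\le0.31\,\alpha_1,\qquad A_1\ge1.55,
$$
and so $\Sigma_1\le0.613+0.25\tau-0.1\tau^2$. Next, $A_2\ge1.18$ and $-0.86\le\alpha_2\le0.3+0.7\tau$, whence $\alpha_2^2\le0.74+0.26\tau$. We write
$$
-\gamma_2=\Delta\mu\sigma^2+\xi\big(\tfrac16g+\tfrac12(1+\mu)+3\br\big)-\tfrac23g\br.
$$
By \eqref{rangeB} this is at least $-0.3$. Since $\Delta\le0.12+0.42\br$, it is at most
$$
0.085+0.556\br+(0.3-0.38\br)(1.12+3.57\br)-0.926\br\le0.44.
$$
Thus $\Sigma_2\le(1-\tau)(0.392+0.487\tau-0.4\tau^2)/1.18$, and
$$
\Sigma_1+\Sigma_2\le0.946+0.331\tau-0.85\tau^2+0.34\tau^3\le0.946+0.331\tau-0.51\tau^2<1.
$$
This proves \eqref{Sigma}, and hence $\F\ge0$.

\medskip
\noindent\emph{The polynomial $\G$.} Put $s_0=s-\sigma$, $k_0=k-\frac12\tau$, $b=c\sigma$ and $\delta=-\frac12\rho^*=\frac12\rho(1-\xi/W)$. Note that $0.35\rho\le\delta\le0.5\rho$. Adding \eqref{A1}--\eqref{A5} and using $\mu W=1-\xi\rho$, we obtain
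\begin{align*}
\G={}&C_1\tau^2+\big(C_0+\tfrac12\tau L_1\big)b^2+2(1+\xi\mu\tau)s_0^2-cL_2bs_0\\
&+2k_0^2+\sigma k_0\big[cL_1b+2(1+\mu\tau)s_0\big]+3n^2+n\big[L_3b+2cL_4s_0\big]\\
&+2at^2-4\br\sigma nt+\xi t\big[\sigma n+2ck_0-6\br c\sigma s_0-(1+5\br)\sigma b\big],
\end{align*}
where
\begin{gather*}
C_0=\tfrac12(1-\rho^2)+\xi\rho\big(2\nu-\tfrac12\big),\qquad C_1=\tfrac32-\tfrac12(1-\xi\rho)(\rho^2+\br)-\tfrac12\xi\rho,\\
L_1=2\mu-\br-\delta,\qquad L_2=1-\mu\tau-\xi(2\rho+2\mu+3\rho\br-\delta),\\
L_3=\sigma^2\big(1+\rho-\xi-\tfrac12\xi\rho\big)+\tau\big(2g-\tfrac12\xi\rho-\delta\big),\qquad L_4=\sigma^2\big(\rho-\tfrac12\xi\big)+\tau g.
\end{gather*}

We start with the terms containing $t$. We have $2a\ge2\br+1.4\rho$ and $2\br t^2-4\br\sigma nt\ge-2\br\sigma^2n^2$. By Young's inequality, the last term of $\G$ is at least
$$
-\tfrac14\rho\sigma^2n^2-\tfrac14k_0^2-\tfrac18s_0^2-\tfrac18\sigma^2b^2-\rho\eps^2\big[1+\rho(6+20\br+68\br^2)\big]t^2.
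$$
The square bracket is at most $11\nu^2$, and $\eps\nu\le0.348$ by \eqref{eps}. So the last of these terms is absorbed by $1.4\rho t^2$. The coefficient of $k_0^2$ is now $\frac74$, and that of $n^2$ is
$$
A=\sigma^2\big(1+\tfrac74\rho\big)+3\tau.
$$
Minimizing in $k_0$ and $n$, and noting that $C_1\ge1$, we get
\begin{equation}\label{Gred}
\G\ge\tau^2+C_2b^2-cLbs_0+C_3s_0^2,
\end{equation}
where
\begin{gather*}
C_2=C_0+\tau\big(\tfrac12L_1-\tfrac17L_1^2\big)-\tfrac18\sigma^2-\frac{L_3^2}{4A},\qquad
C_3=\tfrac{15}8-\tfrac47\sigma^2(1+\mu\tau)^2-\frac{\tau L_4^2}A,\\
L=L_2+\frac{L_3L_4}A+\tfrac47\sigma^2(1+\mu\tau)L_1.
\end{gather*}

By \eqref{eps}, $\eps(2\nu-\frac12)\ge0.44$, so $C_0\ge0.44$. From \eqref{rangeA} and \eqref{rangeB} we find $0.9\le L_1\le1.4$. The coefficient of $\tau$ in $L_3$ lies in $[0,3]$. The coefficient of $\sigma^2$ is positive, and is at most $1+0.83\rho$ for $\rho\le\frac12$ and at most $1+0.74\rho$ for $\rho\ge\frac12$. Hence $0\le L_3\le A$, and the Cauchy--Schwarz inequality gives
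$$
L_3^2/A\le1.11\,\sigma^2+3\tau,\qquad L_4^2/A\le0.364\,\sigma^2+0.854\,\tau.
$$
It follows that
$$
C_2\ge0.037-0.014\tau,\qquad C_3\ge1.3-0.97\tau+0.08\tau^2+0.6\tau^3\ge0.85.
$$
Next, $L_2\ge-1.5$, $L_4\ge0$ and, since $\mu\ge1-0.3\rho$,
$$
L_2+L_4\le1+\rho-\xi(2.5+0.9\rho+3\rho\br)\le1.29.
$$
The last term of $L$ lies in $[0,0.81]$, so $|L|\le2.1$. Finally $\tau^2\ge b^2(\tau+\tau^2)$. Minimizing \eqref{Gred} in $s_0$ therefore gives
$$
\G\ge b^2\Big(\tau+\tau^2+0.037-0.014\tau-\frac{2.1^2}{3.4}\tau\Big)\ge b^2\big(\tau^2-0.32\tau+0.037\big)\ge0.
$$
This completes the proof of Lemma \ref{int}.\qed

\begin{remark}
For the field of the flat disk one has $c=0$ and $s=1$, and the other nine variables in \eqref{matrices} vanish. Then $\F=\G=0$ at every point, and Lemma \ref{int} holds with equality. The equation defining $\varphi$ is the condition that $\G$ be stationary at this configuration.
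\end{remark}

\section{Non-attainment and some examples}

We can now finish the proof of the theorem.

\begin{proof}[Proof of strictness in Theorem \ref{main}]
Suppose that equality holds in \eqref{weak} for a bounded convex domain $\Omega$. Take regular domains $\Omega^i\to\Omega$, with flows $\Omega^i_t$ and non-decreasing functions $\Psi_i$ as in \S 2. The total increase of $\Psi_i$ is $|\partial\Omega^i|/(2\pi j^2)-1/\lambda(\Omega^i)$, which tends to zero by \eqref{usc}. Hence there are times $t_i\to0$ with $D_+\Psi_i(t_i)\to0$.

The domains $\widehat\Omega^i=\Omega^i_{t_i}$ are contained in $\Omega^i$, and $|\partial\widehat\Omega^i|\to|\partial\Omega|$ by \eqref{area}. A proper closed convex subset of $\overline\Omega$ has smaller surface area, so $\widehat\Omega^i\to\Omega$. By \eqref{weak} and \eqref{usc}, $\lambda(\widehat\Omega^i)\to\lambda(\Omega)$. If $E_i$ is a normalized first eigenfield of $\widehat\Omega^i$, then \eqref{dini} gives $\mathcal R(E_i)\to0$.

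The fields $E_i$ are bounded in $H^1$ on uniformly Lipschitz domains. So a subsequence of their extensions by zero converges in $L^2(\R^3)$ and, by interior regularity, smoothly on compact subsets of $\Omega$. The limit $E$ is a normalized first eigenfield of $\Omega$, and $\mathcal R(E)=0$ by Fatou's lemma. The open set $\{5|E|>3|B|\}$ is non-empty, so $E$ has constant direction on some ball. By analyticity, after a rotation we have $E=(0,0,u)$ throughout $\Omega$.

Since $E\in H_0(\curl;\Omega)$, the extension of $u$ by zero has $\partial_1u,\partial_2u\in L^2(\R^3)$. Thus $u$ belongs to $H_0^1$ of almost every horizontal section of $\Omega$. Let $A_*$ be the supremum of the areas of these sections, and note that $2A_*<|\partial\Omega|$. The planar Faber--Krahn inequality (see \cite{He}) gives
$$
\lambda(\Omega)=\int_\Omega\big((\partial_1u)^2+(\partial_2u)^2\big)\ge\frac{\pi j^2}{A_*}>\frac{2\pi j^2}{|\partial\Omega|},
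$$
a contradiction.
\end{proof}

We compare the optimal value $2\pi j^2=36.33\ldots$ with two cavities whose spectrum is explicit.

\begin{example}[Box]
For a box with sides $a_1\ge a_2\ge a_3$ one has $\lambda=\pi^2(a_1^{-2}+a_2^{-2})$. The infimum of $\lambda|\partial\Omega|$ over boxes is therefore $4\pi^2=39.47\ldots$, approached by flat boxes with a square base.
\end{example}

\begin{example}[Ball]
For the unit ball $\lambda=(2.7437\ldots)^2$, so $\lambda|\partial\Omega|\approx94.6$. Here $K/H=\frac12$ and $\int_{\partial\Omega}(|B|^2-|E|^2)=2$, so the left-hand side of \eqref{key} equals $j^2$, well below $2\lambda$.
\end{example}

\section{Appendix}

We compute the divergence of each term of \eqref{Y}, at a point where $|B|=1$ and in the notation of \eqref{matrices}. The basis $e_1,e_2,e_3$ is fixed and is not differentiated. Write $u=d\sigma$ and $w=dc$, so that $E=we_2+ue_3$ and $N=ue_1$ at the point. Since $\partial_l|B|=B_{2l}$ and $\partial_l|E|=cE_{2l}+\sigma E_{3l}$, the vector $\Gamma=d\,\nabla\log(|B|/|E|)$ has components
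$$
\Gamma_1=\xi(\rho\sigma-s)+\sigma(1-k)-cn=\sigma W-\xi(s-\sigma)-(\sigma k+cn),\qquad (\Gamma_2,\Gamma_3)=\xi V-U.
$$
For a function $F$ of $r$, the relation $d'=-W$ gives $\nabla F=F^*\,\Gamma/d$.

Because $E$ and $B$ are divergence free, $\dv\nabla_BB=\sum B_{il}B_{li}$, $\dv\nabla_EE=\sum E_{il}E_{li}$ and $\dv\nabla_BE=\sum E_{il}B_{li}$. Hence
\begin{align}
\dv(F\,\nabla_BB)={}&\eps F\big(\tfrac32q^2+2x^2+2v^2\big)+\rho^{-1}F^*\,V\cdot(\xi V-U)\notag\\
&+2\eps F\big(s^2-\rho\sigma s+t_+t_-\big)-\rho^{-1}F^*s\,\Gamma_1,\label{A1}\\[1mm]
\dv(F\,\nabla_EE)={}&FP^2+F^*\,U\cdot(\xi V-U)\notag\\
&+2F\big(n^2+k^2-k\big)+F^*(\sigma k+cn)\Gamma_1.\label{A2}
\end{align}
Next, $\partial_l\big(E\cdot B/|B|^2\big)=E_{2l}-wB_{2l}+uB_{3l}$, and so
\begin{align}
\dv\Big(F\,\frac{E\cdot B}{|B|^2}\nabla_BE\Big)={}&F\big[|R|^2+\xi\sigma(xp+yq_3)+\xi c\big(\tfrac12pq+xy+2zv\big)\big]+F^*c\,R\cdot(\xi V-U)\notag\\
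&+F\big[n^2+\xi\big(\sigma nt_--cns+c(2k-1)t-\tfrac12\rho\tau\big)\big]+F^*cn\,\Gamma_1.\label{A3}
\end{align}

For the fourth term we use
$$
N_{1l}=E_{3l}+uB_{2l}-wB_{3l},\qquad N_{2l}=-uB_{1l},\qquad N_{3l}=wB_{1l}-E_{1l},\qquad \dv N=d^2-1.
$$
The second derivatives of $B$ cancel in $\dv X$. With $[N,B]=\nabla_NB-\nabla_BN$, we find
\begin{align*}
\dv X={}&(\dv N)\,N\cdot\nabla_BB+\nabla_NN\cdot\nabla_BB-\nabla_BN\cdot\nabla_NB+N\cdot\nabla_{[N,B]}B\\
={}&u\big[B_{11}(uB_{11}-3uB_{22}+3wB_{32}-2y)-p_1B_{32}\big]\\
&+u\big[B_{12}(k-2+4uB_{21}-3wB_{31})+n(B_{13}+B_{31})+uB_{13}B_{31}\big].
\end{align*}
Let $\chi=2\rho\br/(|E|^2|B|^2)$. By \eqref{star}, $(2\rho\br)^*=2\rho\mu-4\rho\br$, and therefore
$$
d^2\,\nabla\chi=2r\mu\,\Gamma-8\rho\br\,\nabla|B|.
$$
Since $X=u^2(B_{12}e_1-B_{11}e_2)$ at the point, we obtain
\begin{align}
-\dv(\chi X)={}&2\br\sigma\big[2yq_1+p_1x+\xi q_1(\sigma q_3-3cx)\big]+2\mu\sigma^2q_1(\xi q-cp-\sigma y)\notag\\
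&+2\br\sigma\big[s(k-2)-3\xi cst_--2nt-\xi\sigma t_+t_-\big]+2\mu\sigma^2s\,\Gamma_1.\label{A4}
\end{align}

Finally, $d\,\partial_1c=\sigma\big[\sigma n+\xi t_-+c(1-k)\big]$ and $d^2=\xi\rho$, so that
\begin{equation}\label{A5}
\dv\big(\tfrac12\br\tau N\big)=\tfrac12\br\tau(\xi\rho-1)+\br c\sigma^2\big[\sigma n+\xi t_-+c(1-k)\big]-\tfrac12\rho^*\sigma\tau\,\Gamma_1.
\end{equation}
In each of \eqref{A1}--\eqref{A4}, the first line contributes to $\F$ and the second to $\G$. All of \eqref{A5} contributes to $\G$.

\end{document}
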